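\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}} \newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}} \newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}} \newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}} \newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim} \newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The cubic NLS on spheres at the critical regularity]{Ill-posedness
of the cubic nonlinear Schr\"odinger equation on spheres at the critical
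regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq 3$ and $s_c=\frac d2-1$. The cubic equation
$i\partial_tu+\Delta u=\pm|u|^2u$ on the sphere $\Sp^d$ is known to be
uniformly locally well-posed in $H^s$ for $s>s_c$. We show that this fails
at the scaling-critical endpoint, unlike on flat tori and unlike for higher
odd powers. If $d\neq4$, smooth solutions grow from arbitrarily small to
arbitrarily large $H^{s_c}$-norm in arbitrarily short time. If $d=4$, where
$H^{s_c}$ is the energy space, the flow map is not uniformly continuous on
any neighborhood of the origin, and small solutions can raise the frequency
of almost all of their energy by an arbitrarily large factor in arbitrarily
short time.
\end{abstract}
\maketitle

\section{Introduction and main result}\label{sect:intro}
\noindent
Let $d\geq3$ and let $\Delta$ be the Laplace--Beltrami operator of the round
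sphere $\Sp^d$. We study the Cauchy problem
\begin{equation}\label{eq:nls}
  i\partial_tu+\Delta u=\pm|u|^2u,\qquad u|_{t=0}\in H^s(\Sp^d).
\end{equation}
Smooth solutions conserve the mass and the energy,
\[
\int_{\Sp^d}|u|^2dx\qquad\text{and}\qquad
\int_{\Sp^d}\tfrac12|\nabla u|^2\pm\tfrac14|u|^4\,dx.
\]
On $\R^d$ the symmetry $u\mapsto\lambda u(\lambda^2t,\lambda x)$ singles out
the critical regularity
\[
s_c=\tfrac d2-1.
\]
Thus the critical space is $H^{1/2}$ on $\Sp^3$, and it is the energy space
on $\Sp^4$.

For $s>s_c$ the problem \eqref{eq:nls} is locally well-posed, with a flow map
that is uniformly continuous on bounded sets. This is due to
Burq--G\'erard--Tzvetkov \cite{BGT04,BGT05} and Yang \cite{Y15}. For
instabilities below $s_c$ see \cite{Th08}. Well-posedness at $s=s_c$ holds on
$\R^d$ \cite{CW90} and on rectangular tori \cite{HTT14,KV16}. On spheres,
critical well-posedness holds for all higher odd powers: Herr \cite{H13}
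proved it for the quintic equation on $\Sp^3$, and Zhao \cite{Z16} in general.
The cubic endpoint has remained open in every dimension, see
\cite[Table 1]{Zh25} and the discussion of $\Sp^4$ in \cite{DZZ25}. It is
known that the endpoint $L^4$ Strichartz estimate fails
\cite[Theorem 4]{BGT04}. This obstructs the Picard iteration, but it does not
decide whether the flow is continuous or uniformly continuous. We prove

\begin{theorem}\label{thm:main}
Let $d\geq3$ and fix either sign in \eqref{eq:nls}.
\begin{enumerate}
\item Let $d\neq4$. For every $\eps>0$ there are $t_*\in(0,\eps)$ and a
solution $u\in C^\infty([0,t_*]\times\Sp^d)$ such that
\[
\|u(0)\|_{H^{s_c}}<\eps,\qquad \|u(t_*)\|_{H^{s_c}}>1/\eps.
\]
\item Let $d=4$. For all $\delta,\eps>0$ there are $t_*\in(0,\eps)$ and
solutions $u,\tilde u\in C^\infty([0,t_*]\times\Sp^4)$, with data of
$H^1$-norm less than $2\delta$, such that
\[
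\|u(0)-\tilde u(0)\|_{H^1}<\eps,\qquad
\|u(t_*)-\tilde u(t_*)\|_{H^1}>\delta.
\]
\end{enumerate}
\end{theorem}

Hence uniform well-posedness fails at $s_c$ for every $d\geq3$, and for
$d\neq4$ the flow map is not even continuous at the origin. Part (1) follows
from Theorem \ref{thm:tech}, which describes an almost complete transfer of
energy and also holds on $\Sp^4$. On $\Sp^4$ the conservation laws exclude
norm inflation from small data. We do not decide whether the flow on
$H^1(\Sp^4)$ is merely continuous, nor whether smooth solutions on $\Sp^4$ are
global.

We start from the idea behind \cite{H13}, which builds on \cite{BGT05}. Since
the spectrum is a shifted sequence of squares, a critical multilinear estimate
splits into a bound for products of eigenfunctions in space and a bound for
$\sum c_ne^{itn^2}$ in $L^p_t$. The quintic equation allows $p>4$, where
Bourgain's estimate \cite{B89} has no loss. The cubic equation forces $p=4$,
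where Demeter \cite{D26} and Wang--Xiong \cite{WX26} have recently shown that
the loss is exactly $(\log M)^{1/4}$ for $n\leq M$; see also \cite{L26}. With
this input, the splitting bounds the resonant part of the nonlinearity by
$\log M$. We then show that on a large family of wave packets the resonant
part is asymptotic to $\log M$ times an explicit trilinear map. Because the
two orders agree, we can follow solutions for any fixed multiple of the time
$1/\log M$. In this way any member of a large class of finite-dimensional
Hamiltonian systems can be run inside \eqref{eq:nls}, at any amplitude and in
as short a time as we wish. Congruence conditions on the packets switch off
unwanted interactions and prescribe the strength of the others.

The logarithmic asymptotics and the continuous limit system are modeled on the
work of Faou--Germain--Hani \cite{FGH16} on the two-dimensional torus. The use
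of a finite closed set of resonant modes to transfer energy comes from
Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT10}. In that work and in
its successors, such as \cite{HPTV15,C26}, norms above the critical one grow
over long times. Steering a cascade by auxiliary modes is in the spirit of
\cite{T16}, although here the equation is not modified.

Section \ref{sect:not} contains the setup for zonal functions. Section
\ref{sect:est} contains the multilinear estimates and the reduction to the
resonant system. In Section \ref{sect:models} we embed finite-dimensional
models into \eqref{eq:nls} and construct a model with a cascade. Section
\ref{sect:main} gives the precise form of the main result. The Appendix
contains the proof of a lattice point count, Lemma \ref{lem:count}.

\section{Notation and function spaces}\label{sect:not}
\noindent
From now on $s=s_c$. By a frequency we mean an eigenvalue of
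$(-\Delta+(d-1)^2/4)^{1/2}$, and we use this operator to define the
$H^s$-norm. We work with zonal functions that are even under the antipodal
map. Their frequencies form the set
\[
\cM=\{\tfrac{d-1}2+2j:\ j\in\N_0\}.
\]
Let $Z_\mu$ be the $L^2$-normalized zonal harmonic of frequency $\mu\in\cM$
which is positive at the pole, viewed as a function of the colatitude
$\theta$. Let $\sigma_\xi$ be the uniform probability measure on the sphere of
radius $\xi$ in $\R^d$, and write $\widehat{\sigma_\xi}(x)=\Psi(\xi|x|)$. By
\cite[Theorems 7.32.2 and 8.1.1]{Sz75},
\begin{equation}\label{eq:zonal}
\begin{split}
&|Z_\mu(\theta)|\ls\min\{\mu,1/\theta\}^{\frac{d-1}2}
\quad\text{for }0<\theta\leq\tfrac\pi2,\\
&\mu^{-\frac{d-1}2}Z_\mu(r/\mu)\to c\,\Psi(r)
\quad\text{locally uniformly as }\mu\to\infty,
\end{split}
\end{equation}
with $c>0$. If $u=e^{it\Delta}\sum_\mu\mu^{-s}c_\mu(t)Z_\mu$, then
$\|u\|_{H^s}=\|c\|_{\ell^2}$, and \eqref{eq:nls} becomes
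\begin{equation}\label{eq:coeff}
i\dot c_{\mu_4}=\pm\sum_{\mu_1,\mu_2,\mu_3}K(\mu_1,\ldots,\mu_4)\,
e^{it(\mu_4^2-\mu_1^2+\mu_2^2-\mu_3^2)}c_{\mu_1}\overline{c_{\mu_2}}c_{\mu_3},
\end{equation}
where
\[
K(\mu_1,\ldots,\mu_4)=\Big(\frac{\mu_4}{\mu_1\mu_2\mu_3}\Big)^{s}
\int_{\Sp^d}Z_{\mu_1}Z_{\mu_2}Z_{\mu_3}Z_{\mu_4}\,dx.
\]
For $\xi=(\xi_1,\ldots,\xi_4)\in(0,\infty)^4$ we define
\[
\Gamma(\xi)=c_d\int_{\R^d}\prod_{j=1}^4\xi_j^{\frac{d-1}2}\Psi(\xi_j|x|)\,dx,
\qquad
K_\infty(\xi)=\Big(\frac{\xi_4}{\xi_1\xi_2\xi_3}\Big)^{s}\Gamma(\xi).
\]
The integral converges absolutely since $d\geq3$. The function $\Gamma$ is
continuous, symmetric and homogeneous of degree $d-2$.

\begin{lemma}\label{lem:kernel}
For a suitable $c_d>0$ the following holds.
\begin{enumerate}
\item $|K|\ls1$, and $K=0$ if $\mu_4>\mu_1+\mu_2+\mu_3$. If $N\to\infty$ and
$\mu_j/N\to\xi_j>0$, then $K(\mu_1,\ldots,\mu_4)\to K_\infty(\xi)$.
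\item $K_\infty$ is nonnegative and extends continuously by zero to
$\xi_4\leq0$. If $\xi_1^2+\xi_3^2=\xi_2^2+\xi_4^2$, then
\begin{equation}\label{eq:kinf}
K_\infty(\xi)\ls\frac{\xi_4}{\max\{\xi_1,\xi_2,\xi_3\}}\ls1,
\end{equation}
and if moreover $\xi_2=\xi_4$, then $\Gamma(\xi)>0$.
\item There is $\Gamma_0>0$ such that
$m^{2-d}\,\Gamma(m,m,\omega,\omega)\to\Gamma_0$ as $m\to0$, for every
$\omega>0$.
\end{enumerate}
\end{lemma}
\beg{proof}
Choose two indices $i\neq j$ and bound the other two factors by
$\theta^{-(d-1)/2}$. This cancels the volume element, and Cauchy--Schwarz
gives
\begin{equation}\label{eq:pair}
\int_{\Sp^d}\prod_{k=1}^4|Z_{\mu_k}|
\ls\prod_{k=i,j}\Big(\int_0^\infty\min\{\mu_k,1/\theta\}^{d-1}d\theta
\Big)^{\frac12}\ls(\mu_i\mu_j)^s.
\end{equation}
The vanishing of $K$ follows by comparing polynomial degrees. Then $|K|\ls1$
follows from \eqref{eq:pair} for the two smallest of $\mu_1,\mu_2,\mu_3$. The
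limit in (1) follows from \eqref{eq:zonal} by substituting $\theta=r/N$ and
using dominated convergence. In particular $|\Gamma(\xi)|\ls(\xi_i\xi_j)^s$,
which gives the continuity at $\xi_4=0$.

By Plancherel's theorem, $\Gamma$ is a positive multiple of
$\int(\sigma_{\xi_1}*\sigma_{\xi_3})(\sigma_{\xi_2}*\sigma_{\xi_4})$. The
density of $\sigma_a*\sigma_b$ is positive on the shell with radii $|a-b|$ and
$a+b$, which proves the assertions on the sign. For \eqref{eq:kinf}, let
$\xi'\geq\xi''\geq\xi'''$ be the rearrangement of $\xi_1,\xi_2,\xi_3$. We have
$\xi_4\leq\sqrt2\,\xi'$, and if $\xi_4\geq\xi'/2$ we use (1). Otherwise
$\xi'^2\leq\xi_4^2+2\xi''^2$ shows that $\xi''\gs\xi'$. Then
$\Gamma\ls(\xi_4\xi''')^s$ gives $K_\infty\ls(\xi_4/\xi')^{d-2}$.

Finally, $m^{2-d}\Gamma(m,m,\omega,\omega)$ is a fixed multiple of
\[
\int_0^\infty\Psi(r)^2\,(\omega r/m)^{d-1}\Psi(\omega r/m)^2\,dr.
\]
Since $r^{d-1}\Psi(r)^2=c\cos^2(r-r_0)+o(1)$ as $r\to\infty$, the
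Riemann--Lebesgue lemma gives (3).
\end{proof}

Let $\cN$ be the set of odd $n\geq1$ with $(d-1)(n-1)\equiv0\pmod4$. If
$Q\geq d-1$ and $Q\equiv d-1\pmod 4$, then an odd $n\geq1$ belongs to $\cN$
precisely when $Qn/2\in\cM$. The resonant system for sequences on $\cN$ is
\begin{equation}\label{eq:res}
i\dot v=\pm\cR(v,v,v),\qquad
\cR(a,b,c)_{n}=\!\!\sum_{n_1^2-n_2^2+n_3^2=n^2}\!\!
K_\infty(n_1,n_2,n_3,n)\,a_{n_1}\overline{b_{n_2}}c_{n_3}.
\end{equation}
By \eqref{eq:kinf}, $\cR$ is bounded on $\ell^1(\cN)$.

\begin{definition}\label{def:spaces}
\begin{enumerate}
\item For a compact interval $I$, let $A(I)$ be the space of restrictions to
$I$ of functions $\int e^{it\lambda}d\nu(\lambda)$, normed by the infimum of
the total variation of $\nu$. We put $X(I)=\ell^1(\cM;A(I))$.
\item For $M\geq2$, let $h_M\subset\ell^1(\cN)$ be the space with norm
$\|v\|_{h_M}=\|(1+n/M)v_n\|_{\ell^2(\cN)}$.
\end{enumerate}
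\end{definition}
The space $A(I)$ is a Banach algebra which is invariant under conjugation, and
\begin{equation}\label{eq:wiener}
\|f\|_{L^\infty(I)}\leq\|f\|_{A(I)}\ls
\|f\|_{L^\infty(I)}+|I|\,\|f'\|_{L^\infty(I)}.
\end{equation}
We also record a standard consequence of Gronwall's inequality.

\begin{lemma}\label{lem:gronwall}
Let $T_k$ be real-trilinear maps on Banach spaces $B_k$, with uniformly
bounded norms. Let $y_k\in C^1([0,T];B_k)$ be uniformly bounded in $B_k$, and
assume that $\sup_\tau\|i\dot y_k-T_k(y_k,y_k,y_k)\|_{B_k}\to0$. Then, for
large $k$, the solution of $i\dot z_k=T_k(z_k,z_k,z_k)$ with $z_k(0)=y_k(0)$
exists on $[0,T]$, and $\sup_\tau\|z_k-y_k\|_{B_k}\to0$.
\end{lemma}

\section{Multilinear estimates}\label{sect:est}
\noindent
Lemma \ref{lem:kernel} disposes of the space variable, so that only sums over
squares remain. We use the following theorem of Demeter and Wang--Xiong.

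\begin{lemma}[\cite{D26}, and \cite{WX26}, Theorem 1.1]\label{lem:l4}
For all $M\geq2$ and all complex numbers $c_n$,
\[
\Big\|\sum_{1\leq n\leq M}c_ne^{2\pi itn^2}\Big\|_{L^4(0,1)}
\ls(\log M)^{\frac14}\Big(\sum_n|c_n|^2\Big)^{\frac12}.
\]
\end{lemma}

\begin{prop}\label{prop:tri}
For all $M\geq2$,
\[
\|\cR(a,b,c)\|_{h_M}\ls\log M\,\|a\|_{h_M}\|b\|_{h_M}\|c\|_{h_M}.
\]
\end{prop}
\begin{proof}
By duality and \eqref{eq:kinf}, it suffices to bound
\[
\sum_{n_1^2+n_3^2=n_2^2+n_4^2}(1+n_4/M)\,a_{n_1}b_{n_2}c_{n_3}z_{n_4}
\]
for nonnegative unit vectors $a,b,c\in h_M$ and $z\in\ell^2$. The solutions
with $n_4\in\{n_1,n_3\}$ contribute at most $2$, by Cauchy--Schwarz.

For the other solutions, let $n'\geq n''$ be the two largest of
$n_1,n_2,n_3$. Then $n_4\leq2n'$, and we claim that $n'\leq2n''^2$. This is
clear if $n'=n_2$. If $n'=n_1$, then
$n_1\leq|n_1^2-n_4^2|=|n_2^2-n_3^2|$, and the case $n'=n_3$ is the same.

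Fix the ordering of $n_1,n_2,n_3$ and restrict to
$2^j\leq1+n''/M<2^{j+1}$, where $j\geq0$. All four frequencies are then
$O(4^jM^2)$. We move the weight from $n_4$ to $n'$, and the factor with index
$n''$ has $\ell^2$-norm at most $2^{-j}$. The sum is at most the integral over
$(0,1)$ of a product of four exponential sums. By H\"older's inequality and
Lemma \ref{lem:l4} it is $O(2^{-j}\log(2^jM))$. Now sum over $j$.
\end{proof}

The next lemma shows that the factor $\log M$ is attained. Let $P$ be an odd
positive integer. We call a class $a$ modulo $P$ \emph{regular} if, for every
prime power $p^e$ exactly dividing $P$, we have $a\equiv p^{2j}w^2\pmod{p^e}$
with $p\nmid w$ and $0\leq2j<e$. Let $r(a)$ be the number of square roots of
$a$ modulo $P$. For $W\in C_c((0,\infty)^3\times\R)$ we put
\begin{equation}\label{eq:bracket}
[W](\xi)=\iint W(\xi_1,\xi_2,\xi_3,\xi)\,\frac{d\xi_1d\xi_3}{\xi_2},
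\qquad \xi_2=(\xi_1^2+\xi_3^2-\xi^2)^{\frac12},
\end{equation}
where we integrate over $\xi_1,\xi_3>0$ with $\xi_1^2+\xi_3^2>\xi^2$.

\begin{lemma}\label{lem:count}
There is $\kappa=\kappa(d,P)>0$ such that, for all regular $a_1,a_2,a_3$ and
all such $W$,
\begin{multline*}
\frac1{M\log M}
\sum_{\substack{n_j\in\cN,\ n_j^2\equiv a_j\,(P)\\ n_1^2-n_2^2+n_3^2=n^2}}
W\Big(\frac{n_1}M,\frac{n_2}M,\frac{n_3}M,\frac nM\Big)\\
=\kappa\,r(a_1)r(a_2)r(a_3)\,\one_{n^2\equiv a_1-a_2+a_3\,(P)}\,[W](n/M)+o(1)
\end{multline*}
as $M\to\infty$, uniformly in $n\in\cN$.
\end{lemma}
The proof is given in Appendix \ref{asect:count}.

To remove the nonresonant terms we work in $\ell^1$, where there is no loss.
For $I=[t_0,t_1]$, let $\cI(a,b,c)(t)$ be the integral from $t_0$ to $t$ of
the sum in \eqref{eq:coeff}, with $c_{\mu_1}\overline{c_{\mu_2}}c_{\mu_3}$
replaced by $a_{\mu_1}\overline{b_{\mu_2}}c_{\mu_3}$.

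\begin{lemma}\label{lem:duhamel}
If $|I|\leq1$, then
\[
\|\cI(a,b,c)\|_{X(I)}\ls|I|^{\frac12}\|a\|_{X(I)}\|b\|_{X(I)}\|c\|_{X(I)}.
\]
\end{lemma}
\begin{proof}
The identities
\[
\int_{t_0}^te^{it'\lambda}dt'=\frac{e^{it\lambda}-e^{it_0\lambda}}{i\lambda}
=e^{it_0\lambda}(t-t_0)\int_0^1e^{i(t-t_0)y\lambda}dy
\]
and \eqref{eq:wiener} show that this function has $A(I)$-norm
$O(\min\{|I|,|\lambda|^{-1}\})$. Since $|K|\ls1$, the claim follows by
superposition from
\[
\sup_{\lambda\in\R}\sum_{\mu\in\cM}\min\{|I|,|\mu^2-\lambda|^{-1}\}
\ls|I|^{\frac12}.
\]
This holds because $|\mu^2-\lambda|\geq(\mu-\max\{\lambda,0\}^{1/2})^2$.
\end{proof}

For $Q$ as above, the map
\[
E_Qv=\sum_{n\in\cN}v_n\,(Qn/2)^{-s}Z_{Qn/2}
\]
is an isometry from $\ell^2(\cN)$ into $H^s$.

\begin{prop}\label{prop:res}
There is a sequence of integers $Q\to\infty$, $Q\equiv d-1\pmod4$, with the
following property. Let $t_*\leq1$ and let $v\in C([0,t_*];\ell^1(\cN))$
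solve \eqref{eq:res}. Then, for large $Q$ in this sequence, there are smooth
solutions $u_Q$ of \eqref{eq:nls} on $[0,t_*]$ such that
\[
\sup_{0\leq t\leq t_*}\|e^{-it\Delta}u_Q(t)-E_Qv(t)\|_{H^s}\to0.
\]
\end{prop}
\begin{proof}
{\it a)} Let $k\geq d$. By Weyl's equidistribution theorem, those
$Q\equiv d-1\pmod4$ with $\dist(Q\sqrt h,\Z)<1/(4k)$ for some nonsquare
$1\leq h\leq k$ have relative density at most $1/2$. We choose $Q\geq k^2$
outside this set. Along the resulting sequence,
$Q\dist(Q\sqrt h,\Z)\to\infty$ for every positive nonsquare $h$. Therefore
\begin{equation}\label{eq:div}
\sum_{\mu\in\cM,\ 4\mu^2\neq Q^2h}|4\mu^2-Q^2h|^{-1}\to0
\qquad\text{for every integer }h\neq0.
\end{equation}
Indeed, for $h<0$ the sum is $O(1/Q)$. For $h>0$, the terms with
$|2\mu-Q\sqrt h|\geq1$ contribute $O_h(Q^{-1}\log Q)$, and at most two other
terms remain.

{\it b)} Let $I=[0,t_*]$. We have
$\sum_n\sup_t|v_n|\leq\|v(0)\|_{\ell^1}+\int_I\|\dot v\|_{\ell^1}<\infty$.
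The equation then gives the same summability for $\dot v_n$ and $\ddot v_n$.
By \eqref{eq:wiener}, $\sum_n\|v_n\|_{A(I)}<\infty$ and $\dot v_n\in A(I)$.
Put $\tilde c_{Qn/2}=v_n$, and $\tilde c_\mu=0$ for all other $\mu$. The norm
$\|\tilde c\|_{X(I)}$ does not depend on $Q$. We claim that
\begin{equation}\label{eq:residual}
\|\tilde c-\tilde c(0)\pm i\,\cI(\tilde c,\tilde c,\tilde c)\|_{X(I)}\to0.
\end{equation}
Using \eqref{eq:res}, expand this expression as a sum over triples
$(n_1,n_2,n_3)$. By Lemma \ref{lem:duhamel}, each term has norm
$O(\prod_j\|v_{n_j}\|_{A(I)})$ uniformly in $Q$. By dominated convergence it
suffices to treat a single triple.

The integer $h=n_1^2-n_2^2+n_3^2$ is odd. The equation $4\mu_4^2=Q^2h$ holds
precisely when $h=n^2$ with $n\in\cN$ and $\mu_4=Qn/2$. This component carries
the factor $K-K_\infty$, which tends to zero by Lemma \ref{lem:kernel}. In
every other component we integrate by parts once in time. Its $A(I)$-norm is
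then at most $C|4\mu_4^2-Q^2h|^{-1}$, with $C$ independent of $Q$ and $\mu_4$.
So \eqref{eq:residual} follows from \eqref{eq:div}.

{\it c)} As initial data for \eqref{eq:coeff} we take $\tilde c(0)$, truncated
to $n\leq Q$. Split $I$ into finitely many intervals $I'$, independent of $Q$,
on which $|I'|^{1/2}(1+\|\tilde c\|_{X(I)})^2$ is small. On each $I'$ in turn
we apply the contraction principle in the unit ball of $X(I')$ around
$\tilde c$, using Lemma \ref{lem:duhamel} and \eqref{eq:residual}. For large
$Q$ this yields a solution $c$ on $I$ with
$\sup_t\|c-\tilde c\|_{\ell^1}\to0$.

On the support of $K$ we have $\mu_4\leq3\max\{\mu_1,\mu_2,\mu_3\}$. So Lemma
\ref{lem:duhamel} also holds with a weight $\mu^k$ on the left and on one
factor at a time on the right. The data are finitely supported, hence all
weighted norms of $c$ are finite on $I$, and $u_Q$ is smooth.
\end{proof}

Complex conjugation exchanges the two signs in \eqref{eq:res}. From now on we
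take the sign $+$. For the other sign one replaces $v$ by $\bar v$, and
accordingly $b$ by $\bar b$ in \eqref{eq:embed} below.

\section{Finite-dimensional models}\label{sect:models}
\begin{definition}\label{def:model}
A \emph{model} consists of
\begin{enumerate}
\item a finite set $\cA\subset\Z^D$ of \emph{modes}, each with coordinate sum
$1$;
\item frequencies $\omega_\alpha>0$ such that $\alpha\mapsto\omega_\alpha^2$
is the restriction to $\cA$ of a linear form on $\R^D$;
\item arbitrary weights $\gamma_\alpha>0$.
\end{enumerate}
Its equation, for $b\in\C^\cA$, is
\begin{equation}\label{eq:model}
i\dot b_{\alpha_4}=\sum_{\alpha_1-\alpha_2+\alpha_3=\alpha_4}
\Gamma(\omega_{\alpha_1},\ldots,\omega_{\alpha_4})\,
\gamma_{\alpha_1}\cdots\gamma_{\alpha_4}\,
b_{\alpha_1}\overline{b_{\alpha_2}}b_{\alpha_3},
\end{equation}
with all $\alpha_j\in\cA$. Its critical norm is given by
$\|b\|^2=\sum_\alpha\omega_\alpha^{2s}|b_\alpha|^2$.
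\end{definition}
Different modes may have the same frequency. The set
$\cA'=\cA-\cA+\cA$ is in general larger than $\cA$. The next lemma forbids the
extra modes by congruences, and it also produces the weights.

\begin{lemma}\label{lem:labels}
Given a model, there are an odd $P$, a vector $\mathbf a\in\Z^D$, a constant
$r_0>0$ and numbers $\rho_\alpha$ arbitrarily close to
$\gamma_\alpha^2\omega_\alpha$, such that the classes
$a_\beta=\beta\cdot\mathbf a$ modulo $P$ have the following properties.
\begin{enumerate}
\item The classes $a_\alpha$, $\alpha\in\cA$, are distinct and regular, and
$r(a_\alpha)=r_0\rho_\alpha$.
\item If $\beta\in\cA'\setminus\cA$, then $a_\beta$ is not a square modulo
$P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Elements of $\cA'$ have coordinate sum $1$, so no two of them are
proportional. For each $\beta\in\cA'$ we can therefore choose
$x_\beta\in\Z^D$ with $\beta\cdot x_\beta=0$ and $\alpha\cdot x_\beta\neq0$
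for all $\alpha\in\cA\setminus\{\beta\}$. Choose distinct primes
\[
p_\beta\equiv1\mod 8\prod_{\alpha\in\cA\setminus\{\beta\}}
|\alpha\cdot x_\beta|.
\]
By quadratic reciprocity, each of these $\alpha\cdot x_\beta$ is a nonzero
square modulo $p_\beta$. By the prime number theorem in arithmetic
progressions, for a large $R$ we can arrange that $\rho_\alpha=p_\alpha/R$ is
as close to $\gamma_\alpha^2\omega_\alpha$ as we like, for all $\alpha\in\cA$.

Let $P=\prod_\beta p_\beta^3$, and choose
\[
\mathbf a\equiv x_\beta+p_\beta^j(1,\ldots,1)\pmod{p_\beta^3},
\]
with $j=2$ if $\beta\in\cA$ and $j=1$ otherwise. Modulo $p_\beta^3$ we then
have $a_\beta\equiv p_\beta^j$, while $a_\alpha$ is the square of a unit for
$\alpha\in\cA\setminus\{\beta\}$. This gives both properties, with
$r(a_\alpha)=2^{|\cA'|}p_\alpha$.
\end{proof}

\begin{prop}\label{prop:embed}
Let a model and $T,\delta,\eta>0$ be given, together with finitely many
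solutions of \eqref{eq:model} on $[0,T]$. Then there are $N>0$,
$t_*\in(0,\eta)$ and $H^s$-orthonormal functions $\varphi_\alpha$, with
frequencies in $[(1-\eta)N\omega_\alpha,(1+\eta)N\omega_\alpha]$, such that
the following holds. For each of the given solutions $b$ there is a smooth
solution $u$ of \eqref{eq:nls} on $[0,t_*]$ with
\begin{equation}\label{eq:embed}
\sup_{0\leq t\leq t_*}\Big\|e^{-it\Delta}u(t)
-\delta\sum_{\alpha\in\cA}\omega_\alpha^s\,b_\alpha(Tt/t_*)\,\varphi_\alpha
\Big\|_{H^s}<\eta.
\end{equation}
\end{prop}
\begin{proof}
Solutions of \eqref{eq:model} depend continuously on the weights. So we may
assume that $\gamma_\alpha^2=\rho_\alpha/\omega_\alpha$, with $\rho_\alpha$ as
in Lemma \ref{lem:labels}. Constants below may depend on the model and on $P$.

{\it a) A continuous system.}
Let $\cH=L^2((0,\infty),(1+\xi)^2d\xi)^{\cA}$. The sets
$\cN_\alpha=\{n\in\cN:n^2\equiv a_\alpha\pmod P\}$ are disjoint and periodic.
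They have densities $\theta_0\rho_\alpha$, with $\theta_0$ independent of
$\alpha$. Define $\iota_M:\cH\to h_M$ by
\[
(\iota_Mg)_n=\Big(\frac M{\theta_0\rho_\alpha}\Big)^{\frac12}
\int_{n/M}^{(n+1)/M}g_\alpha(\xi)\,d\xi\qquad\text{for }n\in\cN_\alpha,
\]
and $(\iota_Mg)_n=0$ for all other $n$. These maps are uniformly bounded. By
approximation with functions in $C_c$ we obtain
\begin{equation}\label{eq:iota}
\|\iota_Mg\|_{h_M}\to\|g\|_\cH,\qquad\|\iota_Mg\|_{\ell^2}\to\|g\|_{L^2}
\qquad(M\to\infty).
\end{equation}
In the notation \eqref{eq:bracket}, put
\[
\cT(g^1,g^2,g^3)_{\alpha_4}=\!\!\sum_{\alpha_1-\alpha_2+\alpha_3=\alpha_4}\!\!
(\rho_{\alpha_1}\cdots\rho_{\alpha_4})^{\frac12}
\big[K_\infty\,g^1_{\alpha_1}(\xi_1)\overline{g^2_{\alpha_2}(\xi_2)}
g^3_{\alpha_3}(\xi_3)\big].
\]
With $\kappa_1=\kappa r_0^3/\theta_0$, we claim that
\begin{equation}\label{eq:intertwine}
\Big\|\frac{\cR(\iota_Mg^1,\iota_Mg^2,\iota_Mg^3)}{\kappa_1\log M}
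-\iota_M\cT(g^1,g^2,g^3)\Big\|_{h_M}\to0.
\end{equation}

First let $g^j\in C_c((0,\infty))^\cA$. By Proposition \ref{prop:tri} we may
replace the local averages in $\iota_M$ by the values at $n/M$. We apply Lemma
\ref{lem:count} to each triple $(\alpha_1,\alpha_2,\alpha_3)$. By Lemma
\ref{lem:labels}, the main term vanishes unless
$\alpha_4=\alpha_1-\alpha_2+\alpha_3$ lies in $\cA$ and $n\in\cN_{\alpha_4}$.
In that case, after division by $\log M$, its coefficient is
\[
\kappa M\prod_{j=1}^3\frac{r_0\rho_{\alpha_j}}
{(\theta_0\rho_{\alpha_j}M)^{1/2}}
=\kappa_1\frac{(\rho_{\alpha_1}\cdots\rho_{\alpha_4})^{1/2}}
{(\theta_0\rho_{\alpha_4}M)^{1/2}}.
\]
The error is $o(M^{-1/2})$ at each of $O(M)$ values of $n$. This proves
\eqref{eq:intertwine} for such $g^j$.

Proposition \ref{prop:tri} and \eqref{eq:iota} now give
$\|\cT(g^1,g^2,g^3)\|_\cH\ls\prod_j\|g^j\|_\cH$ for these functions. As
$K_\infty\geq0$, Fatou's lemma extends this bound to all $g^j\in\cH$. Both
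terms in \eqref{eq:intertwine} are therefore uniformly bounded trilinear maps.
Hence \eqref{eq:intertwine} holds on $\cH$, uniformly on compact sets.

Let $g\in C^1([0,T'];\cH)$ solve $i\dot g=\cT(g,g,g)$. We apply Lemma
\ref{lem:gronwall} to $\iota_Mg$. For large $M$ this gives $v^M$ on $[0,T']$
with
\begin{equation}\label{eq:vm}
i\dot v^M=\frac{\cR(v^M,v^M,v^M)}{\kappa_1\log M},\qquad
\sup_\tau\|v^M-\iota_Mg\|_{h_M}\to0.
\end{equation}
The sharp power of the logarithm in Lemma \ref{lem:l4} is essential in this
part.

{\it b) Narrow packets.}
Let $Y$ be the space of $\phi:\R\to\C^\cA$ with
$(1+|x|)^4\phi\in L^\infty$. For $0<\eps<1$ define $J_\eps:Y\to\cH$ by
\[
(J_\eps\phi)_\alpha(\xi)=(2/\eps)^{\frac12}\,\omega_\alpha^{s-\frac12}\,\xi\,
\phi_\alpha\Big(\frac{\xi^2-\omega_\alpha^2}\eps\Big).
\]
As maps into $L^2$ these are uniformly bounded, and
\begin{equation}\label{eq:jeps}
\|J_\eps\phi\|_{L^2}^2\to
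\sum_\alpha\omega_\alpha^{2s}\|\phi_\alpha\|_{L^2(\R)}^2\qquad(\eps\to0).
\end{equation}
We substitute $\xi_j^2=\omega_{\alpha_j}^2+\eps x_j$. Since $\omega_\alpha^2$
is linear in $\alpha$, we have $x_2=x_1+x_3-x_4$. This gives
\[
\cT(J_\eps\phi,J_\eps\phi,J_\eps\phi)
=\tfrac\eps2J_\eps\cT_\eps(\phi,\phi,\phi),
\]
where
\begin{gather*}
\cT_\eps(\phi^1,\phi^2,\phi^3)_{\alpha_4}(x_4)
=\!\!\sum_{\alpha_1-\alpha_2+\alpha_3=\alpha_4}\iint k_\eps\,
\phi^1_{\alpha_1}(x_1)\overline{\phi^2_{\alpha_2}(x_2)}
\phi^3_{\alpha_3}(x_3)\,dx_1dx_3,\\
k_\eps=(\rho_{\alpha_1}\cdots\rho_{\alpha_4})^{\frac12}
\Big(\frac{\omega_{\alpha_1}\omega_{\alpha_2}\omega_{\alpha_3}}
{\omega_{\alpha_4}}\Big)^{s-\frac12}
\frac{K_\infty(\xi_1,\ldots,\xi_4)}{\xi_4}.
\end{gather*}
We set $k_\eps=0$ if some $\omega_{\alpha_j}^2+\eps x_j\leq0$. For $\eps=0$
the kernel is constant and equals the coefficient in \eqref{eq:model}.

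The maps $\cT_\eps$ are uniformly bounded on $Y$. Indeed, \eqref{eq:kinf}
gives $k_\eps\ls1/\max\{\xi_1,\xi_2,\xi_3\}$. Where this maximum is at least
$\frac12\min_\alpha\omega_\alpha$, the kernel is bounded, and we use that the
decay $(1+|x|)^{-4}$ is preserved by convolution. In the remaining region,
$|x_j|\sim\eps^{-1}$ for $j\leq3$, $|x_4|\ls\eps^{-1}$, and
$\iint\xi_1^{-1}dx_1dx_3\ls\eps^{-2}$. So this region contributes
$O(\eps^{12-4-2})$ to the operator norm.

Moreover, $k_\eps\to k_0$ locally uniformly. Truncating $\phi$ to a large
interval, we see that $\cT_\eps(\phi,\phi,\phi)\to\cT_0(\phi,\phi,\phi)$ in
$Y$, uniformly on bounded sets of Schwartz functions.

The transform $\check\phi(y)=\int e^{ixy}\phi(x)\,dx$ turns the equation
$i\dot\phi=\cT_0(\phi,\phi,\phi)$ into \eqref{eq:model}, for each $y$
separately. Let $\chi\in C_c^\infty(\R)$ satisfy $0\leq\chi\leq1$, and
$\chi=1$ on $[0,2\pi]$. Then
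\[
\check\phi^0(\tau,y)=\chi(y)\,b(\chi(y)^2\tau)
\]
defines a Schwartz solution $\phi^0$ on $[0,T]$. By Lemma \ref{lem:gronwall},
for small $\eps$ there are solutions of
$i\dot\phi^\eps=\cT_\eps(\phi^\eps,\phi^\eps,\phi^\eps)$ on $[0,T]$ with
$\sup_\tau\|\phi^\eps-\phi^0\|_Y\to0$.

{\it c) Choice of the parameters.}
Let $\eta'>0$. First choose $\chi$ close to $\one_{[0,2\pi]}$, and choose
$\zeta\in C_c(\R)$ with $\|\zeta\|_{L^2}=1$ and with $\check\zeta$ close to
$\one_{[0,2\pi]}$ in $L^2$. By Plancherel's theorem we can arrange that
\[
\sup_\tau\sum_\alpha\omega_\alpha^{2s}
\|\phi_\alpha^0(\tau)-b_\alpha(\tau)\zeta\|_{L^2}^2<\eta'^2.
\]
Let $\zeta^\alpha\in Y$ have $\zeta$ as its $\alpha$-component and no other
component. By part b) and \eqref{eq:jeps}, we can next fix $\eps$ so small
that
\[
\sup_\tau\Big\|J_\eps\phi^\eps(\tau)
-\sum_\alpha b_\alpha(\tau)J_\eps\zeta^\alpha\Big\|_{L^2}<2\eta'.
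\]
We also require that $J_\eps\zeta^\alpha$ has $L^2$-norm within $\eta'$ of
$\omega_\alpha^s$, and support in $|\xi/\omega_\alpha-1|<\eta/2$.

Now apply part a) to $g(\tau)=J_\eps\phi^\eps(\eps\tau/2)$, with $T'=2T/\eps$.
The function $v(t)=\delta v^M(\delta^2\kappa_1t\log M)$ solves \eqref{eq:res}
in $h_M\subset\ell^1$ up to the time
\[
t_*=\frac{2T}{\eps\delta^2\kappa_1\log M}.
\]
By \eqref{eq:iota} and \eqref{eq:vm}, we can fix $M$ so large that
$t_*<\min\{\eta,1\}$ and
\[
\sup_{0\leq t\leq t_*}\Big\|v(t)
-\delta\sum_\alpha b_\alpha(Tt/t_*)\,\iota_MJ_\eps\zeta^\alpha\Big\|_{\ell^2}
<3\delta\eta'.
\]
We also require that $\iota_MJ_\eps\zeta^\alpha$ has $\ell^2$-norm within
$2\eta'$ of $\omega_\alpha^s$, and support in
$|n/(M\omega_\alpha)-1|<\eta$.

Finally we apply Proposition \ref{prop:res} with $Q$ large. Let $N=QM/2$, and
let $\varphi_\alpha$ be the normalization of $E_Q\iota_MJ_\eps\zeta^\alpha$.
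These functions are orthogonal because the sets $\cN_\alpha$ are disjoint. If
$\eta'$ is small enough, \eqref{eq:embed} follows. All choices can be made for
finitely many solutions $b$ at once.
\end{proof}

It remains to find a model with a cascade. We write $\mathbf e_\alpha$ for the
coordinate vectors of $\C^\cA$.

\begin{prop}\label{prop:cascade}
Let $J\in\N$, $L=2^{J/2}$ and $\eta>0$. There are a model, two modes $p_0,p_J$
with $\omega_{p_0}=1$ and $|\omega_{p_J}-L|<\eta$, and a solution $b$ on some
interval $[0,T]$, such that
\begin{equation}\label{eq:cascade}
\|b(0)-\mathbf e_{p_0}\|<\eta,\qquad
\min_{\vartheta\in\R}\|b(T)-e^{i\vartheta}L^{-1}\mathbf e_{p_J}\|<\eta.
\end{equation}
\end{prop}
\begin{proof}
We first allow time-dependent frequency shifts. Then we produce these shifts
by additional modes of small critical norm.

{\it a) A controlled chain.}
Let $p_0,\ldots,p_J$ be the standard basis of $\Z^{J+1}$, and let
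$q_j=2p_{j-1}-p_j$ for $1\leq j\leq J$. We give these modes the weight $1$
and, for a small $\sigma>0$, the frequencies
\[
\omega_{p_j}^2=(2-\sigma)^j,\qquad\omega_{q_j}^2=\sigma(2-\sigma)^{j-1}.
\]
Call a resonance $\alpha_1+\alpha_3=\alpha_2+\alpha_4$ trivial if
$\{\alpha_1,\alpha_3\}=\{\alpha_2,\alpha_4\}$. Every nonzero integer relation
between the modes has the form $\sum_jk_j(q_j+p_j-2p_{j-1})=0$. Looking at the
first and the last nonzero $k_j$, we see that the absolute values of its
coefficients add up to at least $3+\sum|k_j|$. So the only nontrivial
resonances are $q_j+p_j=2p_{j-1}$. Their coefficients $\Gamma_j$ are positive
by Lemma \ref{lem:kernel}.

Write \eqref{eq:model} as $i\dot b=F(b)$, and consider
\begin{equation}\label{eq:control}
i\dot b_\alpha=F_\alpha(b)+w_\alpha(\tau)b_\alpha,\qquad w_\alpha\text{ real}.
\end{equation}
If $b_\alpha=\sqrt{I_\alpha}\,e^{i\vartheta_\alpha}$, the equations for the
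actions are
\begin{gather*}
\dot I_{q_j}=f_j,\qquad\dot I_{p_j}=f_j-2f_{j+1},\\
f_j=2\Gamma_jI_{p_{j-1}}\sqrt{I_{p_j}I_{q_j}}\,
\sin(2\vartheta_{p_{j-1}}-\vartheta_{p_j}-\vartheta_{q_j}),
\end{gather*}
with $f_0=f_{J+1}=0$. For a small $\sigma'>0$ we prescribe
\[
I_{p_0}=\sigma'+1-\frac\tau T,\qquad
I_{q_j}=\sigma'+2^{-j}\frac\tau T,\qquad
I_{p_J}=\sigma'+2^{-J}\frac\tau T,
\]
and $I_{p_j}=\sigma'$ for $0<j<J$. These functions solve the action equations
if $f_j=2^{-j}/T$. For large $T$ we achieve this by setting
$\vartheta_{p_j}=0$ and solving for $\vartheta_{q_j}$. Then
$w_\alpha=(i\dot b_\alpha-F_\alpha(b))/b_\alpha$ is real and continuous, and
$b$ solves \eqref{eq:control}.

If first $\sigma$ and then $\sigma'$ is small enough, this solution satisfies
\eqref{eq:cascade}, because $\omega_{q_j}\to0$ as $\sigma\to0$. By uniform
approximation on $[0,T]$, we may assume that each $w_\alpha$ is a finite sum
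of terms
\begin{equation}\label{eq:cos}
-2\lambda^2\cos(\nu\tau+\nu'),\qquad\lambda>0,\quad\nu,\nu'\in\R.
\end{equation}

{\it b) Frequency shifts from linear couplings.}
For each term \eqref{eq:cos} in $w_\alpha$ we add two \emph{partners} $x,x'$.
They are new basis vectors, with frequency $\omega_\alpha$ and weight $1$, and
they take part only in trivial resonances. Let $F$ now denote the vector field
of the enlarged model. Put
\[
\mathbf b=\begin{pmatrix}b_x\\b_{x'}\end{pmatrix},\qquad
\one=\begin{pmatrix}1\\1\end{pmatrix},\qquad
U=\begin{pmatrix}0&e^{i(\nu\tau+\nu')}\\e^{-i(\nu\tau+\nu')}&0\end{pmatrix}.
\]
For large $R$ we couple the three edges of each triangle $\{\alpha,x,x'\}$:
\begin{equation}\label{eq:triangle}
\begin{split}
i\dot b_\alpha&=F_\alpha(b)+\sum\lambda\sqrt R\;\one\cdot\mathbf b,\\
i\dot{\mathbf b}&=(F_x,F_{x'})^T+RU\mathbf b+\lambda\sqrt R\,b_\alpha\one.
\end{split}
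\end{equation}
The sum runs over the triangles attached to $\alpha$. We use the data from
part a), and zero data for the partners. The quantity
$\sum_\beta|b_\beta|^2$ is conserved, so $b=O(1)$ and
$(F_x,F_{x'})=O(|\mathbf b|)$.

We eliminate the partners adiabatically. Let
$V=\sqrt R\,\mathbf b+\lambda b_\alpha U\one$. Since $U^2$ is the identity and
$\one\cdot U\one=2\cos(\nu\tau+\nu')$, we find
\[
i\dot b_\alpha=F_\alpha(b)+w_\alpha b_\alpha+\sum\lambda\,\one\cdot V,\qquad
i\dot V=RUV+O\Big(1+\sum|V|\Big),
\]
uniformly in $R$. As $U$ is Hermitian, Gronwall's inequality gives $V=O(1)$,
and hence $\mathbf b=O(R^{-1/2})$. Moreover $V=R^{-1}U(i\dot V+O(1))$, so an
integration by parts gives $\int_0^\tau V=O(R^{-1})$. By Gronwall's inequality
again, the components $b_\alpha$ of the chain converge uniformly to the
solution of \eqref{eq:control} as $R\to\infty$. We fix $R$ so that
\eqref{eq:cascade} holds for \eqref{eq:triangle}.

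{\it c) Linear couplings from low frequencies.}
Orient each edge $e=(\beta,\beta')$. In \eqref{eq:triangle} it contributes
$g_eb_{\beta'}$ to $i\dot b_\beta$ and $\overline{g_e}b_\beta$ to
$i\dot b_{\beta'}$, where $g_e(\tau)=g_e(0)e^{i\nu_e\tau}$. We add a new basis
vector $z_e$ and the mode $y_e=z_e+\beta-\beta'$. Both get the frequency $m$
and the weight $\sqrt G$. This is consistent with Definition \ref{def:model},
because $\omega_\beta=\omega_{\beta'}$.

In any resonance, the modes from the pair $\{y_e,z_e\}$ occur equally often on
both sides. Every edge contains a partner, so $\beta-\beta'$ is a difference
of two earlier modes in only one way. Hence the only new nontrivial resonances
are $y_e+\beta'=z_e+\beta$.

We write
\[
(b_{y_e},b_{z_e})=(Gm^{d-2})^{-\frac12}(\mathsf y_e,\mathsf z_e),\qquad
S=\sum_e|\mathsf y_e|^2+|\mathsf z_e|^2.
\]
The new modes contribute $S/G$ to $\|b\|^2$. Let
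$\Gamma_*=\Gamma(1,1,1,1)>0$. Keep $G$ fixed and let $m\to0$. By Lemma
\ref{lem:kernel} (3), the coefficients of \eqref{eq:model} in these variables
converge to those of
\begin{align*}
i\dot{\mathsf y}_e&=G\Gamma_*(2S-|\mathsf y_e|^2)\mathsf y_e,\qquad
i\dot{\mathsf z}_e=G\Gamma_*(2S-|\mathsf z_e|^2)\mathsf z_e,\\
i\dot b_\beta&=F_\beta(b)+2\Gamma_0\Big(Sb_\beta
+\!\sum_{e=(\beta,\beta')}\!\mathsf y_e\overline{\mathsf z_e}\,b_{\beta'}
+\!\sum_{e=(\beta',\beta)}\!\overline{\mathsf y_e}\mathsf z_e\,b_{\beta'}\Big).
\end{align*}
Indeed, the terms by which the earlier modes act on $\mathsf y_e$ and
$\mathsf z_e$ have coefficients $O(Gm^{d-2})$.

In the limit system $|\mathsf y_e|$ and $|\mathsf z_e|$ are constant. We
choose the data such that
\[
2\Gamma_0\,\mathsf y_e\overline{\mathsf z_e}=g_e(0),\qquad
G\Gamma_*(|\mathsf y_e|^2-|\mathsf z_e|^2)=\nu_e.
\]
Then $2\Gamma_0\mathsf y_e\overline{\mathsf z_e}=g_e$ for all times, and
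$S=O(1)$ as $G\to\infty$. The term $2\Gamma_0Sb_\beta$ only produces a common
phase. Up to this phase, the earlier modes solve \eqref{eq:triangle}. We fix
$G$ so large that \eqref{eq:cascade} still holds with the contribution $S/G$.
By continuous dependence on the coefficients, \eqref{eq:cascade} then holds
for the full model when $m$ is small.
\end{proof}

\section{The main result}\label{sect:main}
\noindent
We can now state the precise form of the instability.

\begin{theorem}\label{thm:tech}
Let $d\geq3$, let $L=2^{J/2}$ with $J\in\N$, and let $\delta,\eps>0$. Then
there are $N>0$, $t_*\in(0,\eps)$ and a smooth solution $u$ of \eqref{eq:nls}
on $[0,t_*]$ such that
\[
\|u(0)-\delta\varphi\|_{H^{s_c}}<\eps,\qquad
\|u(t_*)-\delta L^{\frac{d-4}2}\varphi'\|_{H^{s_c}}<\eps.
\]
Here $\varphi$ and $\varphi'$ are unit vectors in $H^{s_c}(\Sp^d)$, with
frequencies in $[(1-\eps)N,(1+\eps)N]$ and $[(1-\eps)LN,(1+\eps)LN]$,
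respectively.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:embed} to the solution from Proposition
\ref{prop:cascade}, with $\eta$ small in terms of $\eps$, $\delta$ and $L$.
Take $\varphi=\varphi_{p_0}$ and
$\varphi'=e^{i\vartheta}e^{it_*\Delta}\varphi_{p_J}$, and note that
$\omega_{p_J}^sL^{-1}\to L^{(d-4)/2}$ as $\eta\to0$.
\end{proof}

For $d=4$ this says that a solution of any prescribed $H^1$-size can move all
but an arbitrarily small part of its energy from frequency $N$ to frequency
$LN$, in arbitrarily short time.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $d\geq5$, we apply Theorem \ref{thm:tech} with $\delta=\eps/2$, with
$\eps/2$ in place of $\eps$, and with $L$ large. If $d=3$, we take
$\delta=\eps+1/\eps$ instead, and $L$ so large that $\delta L^{-1/2}<\eps/2$.
Then the solution $\overline{u(t_*-t)}$ has the required properties.

For $d=4$ we use the model with a single mode and $\omega=\gamma=1$. For
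$0<a<1$ it has the solutions $e^{-i\Gamma_*\tau}$ and
$ae^{-i\Gamma_*a^2\tau}$. Their distance is $1-a$ at $\tau=0$, and $1+a$ at
$T=\pi/(\Gamma_*(1-a^2))$. We choose $a$ close to $1$ and apply Proposition
\ref{prop:embed} to both solutions, with $\eta$ small.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:count}}\label{asect:count}
\noindent
Without the congruence conditions, and after summation in $n$, asymptotics of
this kind are classical, see \cite{HB96}. We need them for each $n$, and we
follow Ingham's elementary approach to the additive divisor problem
\cite{I27}. By uniform approximation from above and below we may assume that
$W$ is real and $C^1$. Constants may depend on $W$ and $P$.

{\it a)} For odd $n_1,\ldots,n_4$ the matrix
\[
X=\frac12\begin{pmatrix}n_1-n_2&n_4-n_3\\n_4+n_3&n_1+n_2\end{pmatrix}
\]
has integer entries, and $4\det X=n_1^2-n_2^2+n_3^2-n_4^2$. We regard $W$ as a
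function of $X$. The sum in question is the sum of $\Theta(X)W(X/M)$ over all
integer matrices of rank one with $X_{12}+X_{21}=n$. Here $\Theta$ is the
indicator function of the congruence conditions on $n_1,n_2,n_3$, which has
period $4P$.

On the support we have $M\ls|X|\leq CM$ and $n\ls M$. We can write
$X=g\,uv^T$ with $g\in\N$ and primitive $u,v\in\Z^2$, uniquely up to a common
sign. At least one of $|u|$ and $|v|$ is at most $\sqrt{CM}$. So the sum equals
$\Sigma_u+\Sigma_v-\Sigma_{uv}$, where the subscripts indicate which of the
vectors are required to obey this bound.

{\it b)} In $\Sigma_{uv}$ we have $g\mid n$. The shorter of the two vectors,
say $u$, satisfies $\sqrt M/g\ls|u|\ls\sqrt{M/g}$. For given $g$ and $u$, the
vectors $v$ lie on the line $u_1v_2+u_2v_1=n/g$, have spacing $|u|$, and
satisfy $|v|\ls M/(g|u|)$. There are $O(M/(g|u|^2))$ of them. Summing over $u$
and $g$, we get
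\[
|\Sigma_{uv}|\ls M\sum_{g\mid n}\frac{\log(2g)}g
\ls M\Big(1+\sum_{p^k\mid n}\frac{\log p}{p^k}\Big)\sum_{g\mid n}\frac1g
\ls M(\log\log M)^2.
\]

{\it c)} In $\Sigma_u$ we absorb $g$ into $v$, so that
\[
\Sigma_u=\frac12\sum_{\substack{u\text{ primitive}\\|u|\leq\sqrt{CM}}}\
\sum_{\substack{v\in\Z^2\\u_1v_2+u_2v_1=n}}\Theta(uv^T)\,W(uv^T/M).
\]
The inner sum runs over $v=v_0+k(u_1,-u_2)$ with $k\in\Z$. Along this line
$\Theta$ has period $4P$ in $k$, and $W$ has bounded variation. Hence the
inner sum equals
\[
M|u|^{-2}\,\Theta_n(u)\,w(u/|u|,n/M)+O(1).
\]
Here $\Theta_n(u)$ is the mean of $\Theta(uv^T)$ over all $v$ modulo $4P$ with
$u_1v_2+u_2v_1\equiv n$. It depends only on $u$ and $n$ modulo $4P$. For a
unit vector $e$, the number $w(e,\xi)$ is the integral of $W(ey^T)$ over the
line $e_1y_2+e_2y_1=\xi$, with respect to arc length. The errors add up to
$O(M)$.

By M\"obius inversion, primitive vectors are equidistributed jointly in
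direction and among the primitive classes modulo $4P$. The functions
$w(\cdot,\xi)$ are uniformly bounded in $C^1$. Partial summation therefore
gives, uniformly in $n$,
\begin{equation}\label{eq:sigmau}
\frac{\Sigma_u}{M\log M}=c_P\,\langle\Theta_n\rangle
\int_{|e|=1}w(e,n/M)\,de+o(1).
\end{equation}
Here $c_P>0$, and $\langle\Theta_n\rangle$ is the mean of $\Theta_n$ over the
primitive classes.

{\it d)} We identify the two factors in \eqref{eq:sigmau}. Over $\R$ or
$\mathbb Q_p$, the cone $\det X=0$ carries the Leray measure
\[
\delta(\det X)\,dX=|X_{11}|^{-1}dX_{11}\,dX_{12}\,dX_{21}
=dX_{11}\,dX_{12}\,dz,\qquad z=X_{21}/X_{11}.
\]
It is invariant under transposition and under exchange of the rows. Over $\R$,
the last expression shows that the image of $de\,dy$ under $X=ey^T$ is a
constant multiple of it. The same holds over $\Z_p$ for the image of Haar
measure on $\{u\text{ primitive},\ v\in\Z_p^2\}$ under $X=uv^T$. Indeed, where
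$u_1$ is a unit, $(X_{11},X_{12})=u_1v$ and $z=u_2/u_1$ are uniformly
distributed. Elsewhere we exchange the rows.

Up to constants, the two factors in \eqref{eq:sigmau} are thus the densities
in the variable $n_4$ of $W$ and of $\Theta$, taken against
$\delta(n_1^2-n_2^2+n_3^2-n_4^2)\,dn_1\cdots dn_4$. The first density is taken
over $\R$, and it is a multiple of $[W](n/M)$. The second is taken over
$\prod_{p\mid2P}\Z_p$, and it is the density at $n^2$ of the image of
$\Theta\,dn_1dn_2dn_3$ under $n_1^2-n_2^2+n_3^2$.

Let $p^e$ exactly divide $P$. Since $a_j$ is regular, Hensel's lemma shows
that every element of $a_j+p^e\Z_p$ has two square roots, all of the same
absolute value. So squaring maps Haar measure on $\{n_j^2\equiv a_j\}$ to a
multiple of Haar measure on $a_j+p^e\Z_p$. The multiple is the number of
square roots of $a_j$ modulo $p^e$. At $p=2$, squaring maps Haar measure on
the closure of $\cN$ to a multiple of Haar measure on $1+8\Z_2$, and this set
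contains $n^2$. Convolving these uniform measures, we obtain
\[
\langle\Theta_n\rangle=c(d,P)\,r(a_1)r(a_2)r(a_3)\,
\one_{n^2\equiv a_1-a_2+a_3\,(P)},\qquad c(d,P)>0.
\]
By the invariance under transposition, $\Sigma_v$ has the same main term as
$\Sigma_u$. This proves the lemma.\qed

\end{document}
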